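\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\Kur}{K_v^{\mathrm{ur}}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Lehmer's problem for elliptic curves and dynamical systems via energy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Lehmer's conjecture for every elliptic curve over $\Q$, up to an arbitrarily small loss in the exponent: a non-torsion point of degree $n$ has canonical height at least $n^{-1}\exp(-C\sqrt{\log 2n})$. The exponent $1+\eps$ was known for curves with complex multiplication, while the general exponent was $3+\eps$. Our bound holds for any elliptic curve over a number field that has one supersingular place. It follows from a theorem on endomorphisms of projective space that reduce to Frobenius at one place, which we prove by comparing upper and lower estimates of a discrete energy. Further applications concern abelian varieties, and the generalized Mahler measures of Julia sets, including those of $z^2+c$ for all integers $c$.
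\end{abstract}

\maketitle

\section{Small heights and Lehmer's problem}

Let $E\subset\C$ be a compact set of logarithmic capacity $1$. Denote by $g_E$ the Green function of its unbounded complementary component with pole at infinity, extended by zero to the rest of the plane. For a polynomial $P_n(z)=a_n\prod_{k=1}^n(z-z_k)$ with integer coefficients, the generalized Mahler measure \cite{Pr2} is given by
\[
\log M_E(P_n):=\log|a_n|+\sum_{k=1}^n g_E(z_k).
\]
Suppose that $g_E$ is H\"older continuous. The energy estimate of Pritsker \cite[Theorem 2.1]{Pr1} then gives
\begin{align}\label{1.1}
\sum_{j\neq k}\log|z_j-z_k|\le 2n\sum_{k=1}^n g_E(z_k)+O(n\log n).
\end{align}
If the zeros are simple, the discriminant of $P_n$ is a non-zero integer, and the same method shows that the zeros approximate the equilibrium measure of $E$ with an error of order $\sqrt{\log(nM_E(P_n))/n}$, see \cite[Theorem 2.6]{Pr1}. One would like to know how small $\log M_E(P_n)$ can be without vanishing. For the unit disk this is Lehmer's problem, and Dobrowolski \cite{Do} proved the lower bound $c(\log\log n/\log n)^3$.

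The question has a natural general form. Let $K$ be a number field, and let $f:\PP^m\to\PP^m$ be a morphism over $K$ given by forms of degree $d\ge2$. Write $f^j$ for its iterates and $h$ for the absolute logarithmic Weil height. The canonical height \cite{CS}
\[
\hat h_f(x):=\lim_{j\to\infty}d^{-j}h(f^j(x)),\quad x\in\PP^m(\overline K),
\]
satisfies $\hat h_f\circ f=d\,\hat h_f$, and vanishes exactly at the preperiodic points. If $f\in\Z[z]$ is monic with filled Julia set $E$, and $P_n$ is the minimal polynomial of $x$ over $\Z$, then $n\hat h_f(x)=\log M_E(P_n)$. The dynamical Lehmer conjecture \cite[Conjecture 3.25]{Si1} predicts for $m=1$ that
\begin{align}\label{1.2}
\hat h_f(x)\ge\frac{c}{n},\quad n=[K(x):K],
\end{align}
whenever $x$ is not preperiodic, with $c>0$ independent of $x$. For Latt\`es maps, this is the older Lehmer conjecture for elliptic curves.

Little is known about \eqref{1.2} for a general map. The counting theorem of Baker \cite{Ba} gives a lower bound of the form $\exp(-Cn\log 2n)$. Habegger and Schmidt \cite{HS1} obtained the bound $c/n^2$ for a class of postcritically finite polynomials $z^p+b$, by adapting Dimitrov's proof \cite{Di} of the Schinzel--Zassenhaus conjecture. See \cite{HS2} and \cite{Ca} for recent developments of that method.

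We say that $f$ has {\em purely inseparable reduction} if the following holds after a finite extension of $K$ and a linear change of coordinates. There is a finite place $v$ such that $d$ is a power of its residue characteristic, and $f$ is given by forms $F_0,\dots,F_m$ with $v$-integral coefficients satisfying
\begin{align}\label{1.3}
F_i\equiv\sum_{j=0}^m a_{ij}X_j^d \pmod v,\qquad \det(a_{ij})\not\equiv0\pmod v.
\end{align}
This condition involves one place only, and imposes nothing on the complex dynamics of $f$. For instance, it holds for $z^d+b$ whenever $d$ is a prime power and $b$ is an algebraic integer. Our main result is the following.

\begin{theorem}\label{thm1.1}
Let $f:\PP^m\to\PP^m$ be a morphism of degree $d\ge2$ over a number field $K$, with purely inseparable reduction. There is a constant $C_1>0$ such that every point $x\in\PP^m(\overline K)$ that is not preperiodic satisfies
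\begin{align}\label{1.4}
\hat h_f(x)\ge\frac1n\exp\left(-C_1(\log 2n)^{m/(m+1)}\right),\quad n=[K(x):K].
\end{align}
In particular, $\hat h_f(x)\ge c(f,K,\eps)\,n^{-1-\eps}$ for every $\eps>0$, with $c(f,K,\eps)>0$.
\end{theorem}

The principal application is to the N\'eron--Tate height $\hat h$ on an elliptic curve $\cE/K$. The first bound of polynomial order is due to Anderson and Masser \cite{AM}. To our knowledge, the best estimate for an arbitrary curve, even over $\Q$, has been that of Masser \cite{Ma}.

\medskip
\noindent{\bf Theorem M.} {\em There is $c=c(\cE/K)>0$ such that every non-torsion point $P\in\cE(\overline K)$ of degree $n$ over $K$ satisfies $\hat h(P)\ge c\,n^{-3}(\log 2n)^{-2}$.}
\medskip

For curves with non-integral $j$-invariant, the exponent $3$ was lowered to $2$ by Hindry and Silverman \cite{HiS}, and to $15/8$ by David \cite{Da}. Laurent \cite{La} proved the analogue of Dobrowolski's bound for curves with complex multiplication, and Galateau and Mah\'e \cite{GM} proved the conjecture for points that generate Galois extensions. We obtain the conjectured exponent without these assumptions. A {\em supersingular place} of $\cE$ means a place of a finite extension of $K$ at which $\cE$ has good supersingular reduction.

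\begin{theorem}\label{thm1.2}
Let $\cE$ be an elliptic curve over a number field $K$, with at least one supersingular place. There is a constant $C_2>0$ such that every non-torsion point $P\in\cE(\overline K)$ satisfies
\begin{align}\label{1.5}
\hat h(P)\ge\frac1n\exp\left(-C_2\sqrt{\log 2n}\right),\quad n=[K(P):K].
\end{align}
In particular, \eqref{1.5} holds for every elliptic curve over $\Q$, and for every elliptic curve over a number field with a real embedding.
\end{theorem}

The last assertion rests on the theorem of Elkies \cite{El1,El2} that such curves have infinitely many supersingular primes. The method of Dobrowolski and Laurent needs lifts of Frobenius at many primes of size at most a power of $\log n$, and the supersingular primes known to exist are far too sparse for it. We work with a single prime, which stays fixed as $n\to\infty$.

\section{Energy estimates and further applications}

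In this section we state the two estimates that imply Theorem \ref{thm1.1}. Let $\pi\in K$ be a uniformizer at $v$, and let $\kappa$ be the residue field, of characteristic $p$. We shall see that passing to an iterate reduces \eqref{1.3} to the case of forms of degree $q$ with
\begin{align}\label{2.1}
F_i\equiv X_i^q\pmod\pi,\quad 0\le i\le m,\qquad q\text{ a power of }\#\kappa.
\end{align}
Fix an embedding $\overline K\subset\overline K_v$, and let $\ord$ be the valuation on $\overline K_v$ with $\ord\pi=1$. A coordinate vector is {\em normalized} if its entries are integral and one of them is a unit. We define the $v$-adic energy of a set $Y=\{y_1,\dots,y_N\}\subset\PP^m(\overline K_v)$ by
\begin{align}\label{2.2}
I_v(Y):=\inf\ \ord\det\big(B_k(y_l)\big)_{k,l=1}^N.
\end{align}
Here the points are represented by normalized vectors, and the infimum is over all forms $B_1,\dots,B_N$ of a common degree with integral coefficients in $K_v$. If $m=1$ and $Y$ lies in the closed unit disk, the infimum is attained by the Vandermonde determinant. In that case $I_v(Y)=\sum_{k<l}\ord(y_k-y_l)$ is the usual discrete energy, up to normalization.

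Points of small height cannot have large energy.

\begin{theorem}\label{thm2.1}
Suppose that $f$ satisfies \eqref{2.1}. If $Z\subset\PP^m(\overline K)$ is a set of $N\ge2$ points that is stable under $\Gal(\overline K/K)$, then
\begin{align}\label{2.3}
\frac{I_v(Z)}{N}\le C_3\left(\sum_{y\in Z}\hat h_f(y)+\log N\right),
\end{align}
where $C_3>0$ does not depend on $Z$.
\end{theorem}

This is a counterpart of \eqref{1.1} combined with the product formula, and is essentially known. For $m=1$ it follows from Baker \cite{Ba}, whose use of bases built from the iterates of $f$ was carried to higher dimensions by Looper \cite{Lo}. We include a short proof along the same lines. The new ingredient is the opposite estimate for a segment of an orbit.

\begin{theorem}\label{thm2.2}
Suppose that $f$ satisfies \eqref{2.1}, and that $x\in\PP^m(\overline K)$ is not preperiodic. Let $Z_j$ be the set of conjugates of $f^j(x)$ over $K$, and put $n_j:=\#Z_j$. Let $r,J\in\N$ and $t:=4r^m$ satisfy
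\begin{align}\label{2.4}
4(tr)^m\le q^t\quad\text{and}\quad q^Jn_J\ge q^{3t}n_0.
\end{align}
Then the set $Z:=Z_{J-t+1}\cup\dots\cup Z_J$ satisfies
\begin{align}\label{2.5}
\frac{I_v(Z)}{\#Z}\ge r^{m+1}.
\end{align}
\end{theorem}

The reason for \eqref{2.5} is easiest to see when $m=1$ and $K(x)/K$ is unramified at $v$. Since $f$ reduces to Frobenius, all the sets $Z_j$ occupy the same residue classes. Each application of $f$ improves a congruence by one power of $\pi$. After $t$ initial steps, the next $t$ sets therefore form clusters of at least $t$ points that agree modulo $\pi^t$. The energy per point is then at least of order $t^2$, while the height has grown only by a factor $q^{O(t)}$. Hence the term $\log N$ in \eqref{2.3} is overcome when $t$ is of order $\sqrt{\log n}$. Ramified points need a separate argument, and the second condition in \eqref{2.4} controls the possible drop of the degrees $n_j$.

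Playing Frobenius congruences against a determinant is the idea of Dobrowolski \cite{Do}, in the form given by Cantor and Straus \cite{CSt}. The improvement of congruences under $p$-th powers is classical, and is used for height bounds in \cite{ADZ}, \cite{Di} and \cite{HS1}. A single supersingular prime also underlies Habegger's theorem \cite{Ha} on fields generated by torsion points. Jones and Levy \cite{JL} used a hypothesis like \eqref{1.3} to control the degrees of iterated preimages.

We turn to further applications. An abelian variety over a finite field is supersingular if it is geometrically isogenous to a power of a supersingular elliptic curve.

\begin{corollary}\label{cor2.3}
Let $A$ be an abelian variety over a number field $K$, having good supersingular reduction at some place of a finite extension of $K$. Let $\hat h$ be the N\'eron--Tate height of an ample symmetric line bundle. For every $\eps>0$ there is $c>0$ such that
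\[
\hat h(P)\ge c\,[K(P):K]^{-1-\eps}
\]
for all non-torsion $P\in A(\overline K)$.
\end{corollary}

For a general abelian variety of dimension $g$, Masser's method gives the exponent $2g+1+\eps$. We refer to David and Hindry \cite{DH} for the history, and for the case of complex multiplication.

The next statement returns to the question with which we began. It covers disconnected Julia sets, such as that of $z^2+1$.

\begin{corollary}\label{cor2.4}
Let $f\in\Z[z]$ be monic of degree $d=p^s\ge2$, where $p$ is prime, and suppose that $f(z)\equiv z^d+f(0)\pmod p$. Let $E$ be the filled Julia set of $f$. Every $P_n\in\Z[z]$ of degree $n\ge1$ satisfies either $M_E(P_n)=1$ or
\[
\log M_E(P_n)\ge\exp\left(-C_4\sqrt{\log 2n}\right),
\]
where $C_4>0$ depends only on $f$.
\end{corollary}

In dimension one, the exponent of $n$ cannot be improved for any map or any curve.

\begin{example}\label{ex2.5}
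Let $m=1$, fix a point $x_0$ that is not preperiodic, and choose $x_k$ with $f^k(x_k)=x_0$. Then $\hat h_f(x_k)=d^{-k}\hat h_f(x_0)$ and $[K(x_k):K]\le d^k[K(x_0):K]$. Thus the products $[K(x_k):K]\,\hat h_f(x_k)$ are bounded, while the degrees tend to infinity by Northcott's theorem. Division points of a non-torsion point give the same conclusion on an elliptic curve.
\end{example}

We do not remove the exponential factor from \eqref{1.4} or \eqref{1.5}, so that \eqref{1.2} itself remains open. For power maps and for curves with complex multiplication, the bounds of \cite{Do} and \cite{La} are sharper than ours. We do not know whether every elliptic curve over a totally imaginary field has a supersingular place. Finally, for points whose multiples are Zariski dense in an abelian variety of dimension $g>1$, the exponent conjectured in \cite{DH} is $1/g$, which we do not reach.

\section{Proofs}

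We first recall the local decomposition of canonical heights, see \cite{CS} and \cite[Ch. 5]{Si1}. Let $F=(F_0,\dots,F_m)$ satisfy \eqref{2.1}, and write $F^{(j)}=(F_0^{(j)},\dots,F_m^{(j)})$ for its iterates, with $F_i^{(0)}=X_i$. For each place $w$ of $K$, fix an absolute value $|\cdot|_w$ on $\overline K$ that lies above $w$ and extends a standard absolute value of $\Q$. Put $\nu_w:=[K_w:\Q_w]/[K:\Q]$ and $\|X\|_w:=\max_i|X_i|_w$. The homogeneous Green function
\[
G_w(X):=\lim_{j\to\infty}q^{-j}\log\|F^{(j)}(X)\|_w,\quad X\neq0,
\]
satisfies $G_w\circ F=qG_w$ and $\big|G_w(X)-\log\|X\|_w\big|\le c_w$. The constants $c_w$ vanish at all places of good reduction, so for $w=v$ and for all but finitely many other $w$. It follows that
\begin{align}\label{3.1}
\log\|F^{(j)}(X)\|_w\le q^jG_w(X)+c_w,\quad j\ge0.
\end{align}
Let $X_y$ be the coordinate vector of $y$ whose first non-zero entry is $1$. For a finite Galois stable set $Z$, we have
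\begin{align}\label{3.2}
\sum_{y\in Z}\hat h_f(y)=\sum_w\nu_w\sum_{y\in Z}G_w(X_y).
\end{align}

We also need some local facts. Let $\Kur$ be the maximal unramified extension of $K_v$. Its ring of integers $\cO$ is a discrete valuation ring with uniformizer $\pi$ and residue field $\overline\kappa$. An extension of $\Kur$ of degree $e$ is totally ramified, and its ring of integers $R$ is generated by a root of an Eisenstein polynomial. Hence there is an isomorphism of $\overline\kappa$-algebras
\begin{align}\label{3.3}
R/\pi R\cong\overline\kappa[S]/(S^e).
\end{align}
The energy $I_v$ is non-negative, and the Laplace expansion of a determinant shows that
\begin{align}\label{3.4}
I_v(Y\cup Y')\ge I_v(Y)+I_v(Y')\quad\text{if }Y\cap Y'=\emptyset.
\end{align}
Points with the same reduction lie in a common standard affine chart, in which their coordinates are integral. We denote the affine coordinates in such a chart by $T=(T_1,\dots,T_m)$. The following lemma is a version of the local estimate in the $p$-adic determinant method, cf. Heath-Brown \cite{HB}.

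\begin{lemma}\label{lem3.1}
Let $Y\subset\PP^m(\overline K_v)$ be a finite set of points with the same reduction, and let $s>0$. Put
\[
\mathfrak a:=\{B\in\cO[T]:\ \ord B(y)\ge s\text{ for all }y\in Y\}.
\]
If the image $\overline{\mathfrak a}$ of this ideal in $\overline\kappa[T]$ has codimension at most $\ell$, then
\[
I_v(Y)\ge sk\,(\#Y-k^m\ell)\quad\text{for every }k\in\N.
\]
\end{lemma}

\begin{proof}
Fix a monomial order, and let $\Lambda$ be the set of exponents of the monomials that are not leading monomials of elements of $\overline{\mathfrak a}$. These monomials form a basis of the quotient by $\overline{\mathfrak a}$, so that $\#\Lambda\le\ell$. For an exponent $a$, define $\lfloor a/k\rfloor$ coordinatewise. If $\lfloor a/k\rfloor\notin\Lambda$, choose $B\in\overline{\mathfrak a}$ with leading monomial $T^{\lfloor a/k\rfloor}$. Then $T^a$ is the leading monomial of a multiple of $B^k$. Hence $\overline\kappa[T]/\overline{\mathfrak a}^{\,k}$ is spanned by the monomials $T^a$ with $\lfloor a/k\rfloor\in\Lambda$, of which there are at most $k^m\ell$.

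Let $W$ be the $\cO$-span of these monomials. We have shown that $\cO[T]=W+\mathfrak a^k+\pi\cO[T]$. Substituting this identity into itself gives
\[
\cO[T]=W+\mathfrak a^k+\pi^M\cO[T],\quad M\in\N.
\]
Take $M\ge sk$. For any $B\in\cO[T]$, the vector $(B(y))_{y\in Y}$ is then the sum of an integral vector from a fixed subspace of dimension at most $k^m\ell$, and a vector whose entries have order at least $sk$. Decompose every row of the determinant in \eqref{2.2} in this way, and expand by multilinearity. A non-zero term has at most $k^m\ell$ rows of the first kind, so its order is at least $sk(\#Y-k^m\ell)$.
\end{proof}

The next two proofs use Theorems \ref{thm2.1} and \ref{thm2.2}, which are established independently afterwards.

\begin{proof}[Proof of Theorem \ref{thm1.1}]
The canonical height is unchanged by a change of coordinates and by passing to an iterate. Enlarging $K$ does not increase the degree of $x$, and the right hand side of \eqref{1.4} decreases in $n$. We may thus assume that \eqref{1.3} holds over $K$. The reduction of $F^{(j)}$ is then the map $X\mapsto(X_0^{d^j},\dots,X_m^{d^j})$ followed by a matrix $M_j\in\mathrm{GL}_{m+1}(\kappa)$. Choose $j\ge1$ such that $d^j$ is a power of $\#\kappa$. Raising to the power $d^j$ fixes the entries of $M_j$, so that $M_{jk}=M_j^k$ for all $k$. Taking $k$ to be the order of $M_j$, and replacing $f$ by $f^{jk}$, we may assume \eqref{2.1}.

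We use the notation of Theorem \ref{thm2.2}, so that $n=n_0\ge n_1\ge\dots\ge1$. Set
\[
r:=\left\lceil C(\log 2n)^{1/(m+1)}\right\rceil,\qquad t:=4r^m.
\]
If $C$ is sufficiently large in terms of $m$ and $C_3$, then for all $n\ge1$ we have
\begin{align}\label{3.5}
4(tr)^m\le q^t\quad\text{and}\quad C_3\log(tn)\le\tfrac12r^{m+1}.
\end{align}
Let $J$ be the least index with $q^Jn_J\ge q^{3t}n$. Then $J\ge3t$. By the minimality of $J$ and the inequality $n_J\le n_{J-1}$, we have $q^jn_j\le q^{3t+1}n$ for all $j\le J$. The points of $Z_j$ have height $q^j\hat h_f(x)>0$, so the sets $Z_j$ are disjoint. Therefore $Z=Z_{J-t+1}\cup\dots\cup Z_J$ satisfies
\[
t\le\#Z\le tn\quad\text{and}\quad\sum_{y\in Z}\hat h_f(y)\le t\,q^{3t+1}n\,\hat h_f(x).
\]
Theorems \ref{thm2.1} and \ref{thm2.2}, together with \eqref{3.5}, now give
\[
r^{m+1}\le\frac{I_v(Z)}{\#Z}\le C_3\,t\,q^{3t+1}n\,\hat h_f(x)+\tfrac12r^{m+1}.
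\]
Hence
\[
n\,\hat h_f(x)\ge\frac{r}{8C_3}\,q^{-3t-1}.
\]
Since $t=O\big((\log 2n)^{m/(m+1)}\big)$, this proves \eqref{1.4}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1.2}]
After enlarging $K$, choose a Weierstrass equation for $\cE$ that is integral at the supersingular place $v$ and has unit discriminant there. Let $p$ be the residue characteristic. Multiplication by $p$ induces a rational function $f$ of degree $p^2$ with
\[
x([p]P)=f(x(P)),\qquad f=\phi_p/\psi_p^2.
\]
The division polynomials $\phi_p$ and $\psi_p^2$ are polynomials in $x$ with $v$-integral coefficients. The first is monic of degree $p^2$, and the second has smaller degree. They remain coprime modulo $v$, where they describe multiplication by $p$ on the reduced curve, see \cite[Exercise 3.7]{Si2}.

The reduced curve is supersingular, so $[p]$ is injective on its geometric points \cite[Theorem V.3.1]{Si2}. The reduction of $f$ is thus an injective map of $\PP^1(\overline\kappa)$ of degree $p^2$. It is therefore purely inseparable, that is, a M\"obius function of $x^{p^2}$. This is \eqref{1.3}. With the usual normalization we have $\hat h_f(x(P))=2\hat h(P)$. Since $[K(x(P)):K]\le n$, Theorem \ref{thm1.1} with $m=1$ gives \eqref{1.5}. The last assertion follows from the theorem of Elkies quoted in Section 1.
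\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2.1}]
For each monomial $X^a=X_0^{a_0}\cdots X_m^{a_m}$ of degree $N$, write $a_i=\sum_ja_{ij}q^j$ with digits $0\le a_{ij}<q$, and put
\[
B_a:=\prod_{i,j}\big(F_i^{(j)}\big)^{a_{ij}}.
\]
This is a $v$-integral form of degree $N$, and $B_a\equiv X^a\pmod\pi$ by \eqref{2.1}. Hence the $B_a$ are a basis for the forms of degree $N$ over $K$. Each $B_a$ is a product of at most $b_N:=(m+1)q(1+\log_qN)$ factors, so \eqref{3.1} gives
\begin{align}\label{3.6}
\log|B_a(X)|_w\le NG_w(X)+b_Nc_w.
\end{align}

Forms of degree $N$ can take arbitrary values at $N$ distinct points, as one sees from products of linear forms. We can therefore select $N$ of the forms $B_a$ for which
\[
\Delta:=\det\big(B_a(X_y)\big)_{a,\ y\in Z}\neq0.
\]
The Galois group permutes the columns, so $\Delta^2\in K$, and the product formula gives $\sum_w\nu_w\log|\Delta|_w=0$. By \eqref{3.6},
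\[
\log|\Delta|_w\le N\sum_{y\in Z}G_w(X_y)+Nb_Nc_w+\delta_wN\log N,\quad w\neq v,
\]
where $\delta_w=1$ at the archimedean places and $\delta_w=0$ otherwise. At $v$ we have $G_v(X)=\log\|X\|_v$. Rescaling each $X_y$ to a normalized vector and using \eqref{2.2}, we obtain
\[
\log|\Delta|_v\le N\sum_{y\in Z}G_v(X_y)-I_v(Z)\log\frac1{|\pi|_v}.
\]
Add these inequalities with the weights $\nu_w$. In view of \eqref{3.2}, the result is
\[
\nu_v\,I_v(Z)\log\frac1{|\pi|_v}\le N\sum_{y\in Z}\hat h_f(y)+Nb_N\sum_w\nu_wc_w+N\log N.
\]
Since $b_N=O(\log N)$, we arrive at \eqref{2.3}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2.2}]
The degrees $n_j$ are non-increasing, so \eqref{2.4} implies that $J\ge3t$ and
\begin{align}\label{3.7}
q^jn_j\ge q^{2t}n_0,\quad J-t<j\le J.
\end{align}
The sets $Z_j$ are disjoint, because their points have different heights. Hence $N:=\#Z\ge tn_J$.

The reduction of $Z_0$ is a subset of $\PP^m(\overline\kappa)$ stable under $\Gal(\overline\kappa/\kappa)$. By \eqref{2.1}, the reduction of $f$ acts on $\PP^m(\overline\kappa)$ as an element of this group. In particular it is injective, and all the sets $Z_j$ have the same reduction. It follows that
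\begin{align}\label{3.8}
Z\text{ meets at most }n_J\le N/t\text{ residue classes.}
\end{align}

For real $s>0$, write $y\equiv y'\pmod{\pi^s}$ if the two points have normalized vectors whose difference has all entries of order at least $s$. This is equivalent to the same congruence for the affine coordinates in a chart containing the common reduction, so it is an equivalence relation. The inner binomial coefficients of order $q$ are divisible by $p$. Hence, by \eqref{2.1}, every term of the polynomial $F_i(X+H)-F_i(X)-H_i^q$ is divisible by $\pi$ and by one of the variables $H_0,\dots,H_m$. Since $F$ takes normalized vectors to normalized vectors, we conclude that
\begin{align}\label{3.9}
y\equiv y'\pmod{\pi^s}\quad\Longrightarrow\quad f(y)\equiv f(y')\pmod{\pi^{\min(qs,\,s+1)}}.
\end{align}

Let $U$ be the set of points in $\PP^m(\overline K_v)$ that are congruent modulo $\pi$ to a point of $\PP^m(\Kur)$. We split $Z$ into
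\[
Z':=Z\cap f^t(U)\quad\text{and}\quad Z'':=Z\setminus f^t(U),
\]
and estimate the energies of the two parts separately.

Let $Y$ be a non-empty intersection of $Z'$ with a residue class. Write each $y\in Y$ as $f^t(u_y)$ with $u_y\in U$. Since the reduction of $f$ is injective, the points $u_y$ have the same reduction. Any two points of $\PP^m(\Kur)$ with the same reduction are congruent modulo $\pi$. Hence all the $u_y$ are congruent modulo $\pi$ to one point $\xi\in\PP^m(\Kur)$. For $s\ge1$, the exponent in \eqref{3.9} equals $s+1$. Therefore all points of $Y$ are congruent modulo $\pi^{t+1}$ to $\eta:=f^t(\xi)\in\PP^m(\Kur)$.

We apply Lemma \ref{lem3.1} with $s=t$ and $k=r$. The ideal $\mathfrak a$ contains $T_1-\eta_1,\dots,T_m-\eta_m$, so we may take $\ell=1$. Thus $I_v(Y)\ge tr(\#Y-r^m)$. Summing over the residue classes by \eqref{3.4} and \eqref{3.8}, and recalling that $t=4r^m$, we obtain
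\begin{align}\label{3.10}
I_v(Z')\ge tr\left(\#Z'-\frac N4\right).
\end{align}

The sets $Z$ and $f^t(U)$ are stable under the inertia group $\Gal(\overline K_v/\Kur)$, so $Z''$ is a union of inertia orbits. Let $Y$ be one of them. Its points have the same reduction. Choose $y\in Y$, and write $y=f^j(z)$ with $z\in Z_0$ and $J-t<j\le J$. Let $e:=[\Kur(z):\Kur]$, and let $R$ be the ring of integers of $\Kur(z)$.

We claim that
\begin{align}\label{3.11}
e>q^{j-t}.
\end{align}
Indeed, let $\xi\in\PP^m(\Kur)$ have the same reduction as $z$. Non-zero elements of the maximal ideal of $R$ have order at least $1/e$, so $z\equiv\xi\pmod{\pi^{1/e}}$. If \eqref{3.11} fails, this congruence holds modulo $\pi^s$ with $s=q^{t-j}$. The exponent in \eqref{3.9} equals $qs$ as long as $qs\le1$. After $j-t$ applications of \eqref{3.9}, we find that $f^{j-t}(z)\in U$. Then $y\in f^t(U)$, which contradicts $y\in Z''$.

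Next, we bound $\#Y$ from below. The map $f^j:Z_0\to Z_j$ commutes with $\Gal(\overline K/K)$, which acts transitively on both sets. Thus all its fibers have $n_0/n_j$ elements. It maps the inertia orbit of $z$, which consists of $e$ points of $Z_0$, onto $Y$. Using \eqref{3.7}, we get
\begin{align}\label{3.12}
\#Y\ge\frac{e\,n_j}{n_0}\ge e\,q^{2t-j}.
\end{align}

We now apply Lemma \ref{lem3.1} to $Y$ with $s=1$. The points of $Y$ are conjugate over $\Kur$, so $\mathfrak a$ is the kernel of the homomorphism
\[
\cO[T]\to R/\pi R,\qquad B\mapsto B(y).
\]
In particular, $\pi\in\mathfrak a$. By \eqref{2.1}, the affine coordinates of $y$ are congruent modulo $\pi R$ to the $q^j$-th powers of those of $z$. Under the isomorphism \eqref{3.3}, the image of this homomorphism therefore lies in the subalgebra generated by $S^{q^j}$, which has dimension $\lceil e/q^j\rceil$. Hence we may take $\ell=\lceil e/q^j\rceil$, and \eqref{3.11}--\eqref{3.12} give
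\[
\ell\le e\,q^{-j}+1\le2e\,q^{t-j}\le2q^{-t}\,\#Y.
\]
Choose $k=tr$. The first condition in \eqref{2.4} shows that $k^m\ell\le\#Y/2$, and so $I_v(Y)\ge tr\,\#Y/2$. Summing over the inertia orbits, we obtain
\begin{align}\label{3.13}
I_v(Z'')\ge\frac{tr}2\,\#Z''.
\end{align}

Finally, \eqref{3.4}, \eqref{3.10} and \eqref{3.13} yield
\[
I_v(Z)\ge tr\left(\#Z'+\frac{\#Z''}2-\frac N4\right)\ge\frac{trN}4=r^{m+1}N.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor2.3}]
We extend a multiplication map of $A$ to a projective space, in the spirit of Fakhruddin \cite{Fa}. After enlarging $K$, we may assume that $A$ extends to an abelian scheme $\cA$ with supersingular special fiber over the local ring $O\subset K$ of a place $v$. Some power of the Frobenius endomorphism of a supersingular elliptic curve is multiplication by an integer. Isogenies commute with Frobenius, so the same is true for the special fiber of $\cA$. Thus there is an integer $a\ge2$ such that $q:=a^2$ is a power of $\#\kappa$, and $[a]$ reduces to the $q$-power Frobenius.

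The N\'eron--Tate heights of any two ample symmetric bundles are within constant factors of each other, so we are free to choose the bundle. Let $\cL$ be a sufficiently high power of a relatively ample symmetric bundle on $\cA$. Then $\cL$ is very ample, and the ring $\bigoplus_{k\ge0}H^0(\cA,\cL^k)$ is generated in degree one. Embed $A$ into $\PP^m$ by an $O$-basis $s_0,\dots,s_m$ of $H^0(\cA,\cL)$.

Fix an isomorphism $[a]^*\cL\cong\cL^q$. On the special fiber, it differs by a non-zero constant from the canonical isomorphism under which Frobenius pulls a section back to its $q$-th power. Multiplying by a unit of $O$, we make this constant equal to $1$. Then $[a]^*s_i-s_i^q$ vanishes on the special fiber, so that
\[
[a]^*s_i=s_i^q+\pi H_i(s_0,\dots,s_m)
\]
for some forms $H_i$ of degree $q$ over $O$. The forms $F_i:=X_i^q+\pi H_i$ have no common zero, because their reductions have none. They define a morphism $f$ of $\PP^m$ that satisfies \eqref{2.1} and restricts to $[a]$ on $A$. By the definition of the N\'eron--Tate height as a limit, $\hat h_f$ restricts to the height attached to $\cL$. Theorem \ref{thm1.1} completes the proof.
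\end{proof}

\begin{proof}[Proof of Corollary \ref{cor2.4}]
The map $f$ satisfies \eqref{1.3} at $p$, since its reduction is given by the forms $X_0^d$ and $X_1^d+f(0)X_0^d$. As $f$ is monic with integer coefficients, its local canonical height is $g_E$ at the archimedean place, and $\log^+|z|_w$ at each finite place $w$. If $b$ is the greatest common divisor of the coefficients of $P_n$, then Gauss's lemma gives
\[
\log M_E(P_n)=\log b+\sum_{k=1}^n\hat h_f(z_k).
\]
Suppose that this sum of non-negative terms is positive. If $b\ge2$, the assertion holds for $C_4\ge1$. Otherwise some zero of $P_n$, of degree $n'\le n$ over $\Q$, is not preperiodic. By Theorem \ref{thm1.1}, its $n'$ conjugates contribute at least $\exp(-C_1\sqrt{\log 2n'})\ge\exp(-C_1\sqrt{\log 2n})$.
\end{proof}

\end{document}
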